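\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\def\N{\mathbb N}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\Diff{\mathrm{Diff}}
\def\cL{\mathcal L}
\def\cS{\mathcal S}
\def\cR{\mathcal R}
\def\cB{\mathcal B}
\def\cX{\mathcal X}
\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\def\proof{\noindent{\it Proof:\ }}
\def\fin{\hfill$\Box$\par\medskip}
\title{\Large\bf The optimal arithmetic condition on the spectrum\\ for the linearization of germs in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find a necessary and sufficient condition on a non resonant set $\{\lambda_1,\dots,\lambda_n\}$ for every germ of analytic diffeomorphism with diagonalizable linear part and this spectrum to be analytically linearizable. When the condition fails, there is a non linearizable germ in dimension $n+1$. The condition involves the directions of the small divisors as well as their sizes, and for $n\ge2$ it is strictly weaker than the Brjuno condition. In particular, Yoccoz's theorem on the necessity of the Brjuno condition fails in every dimension greater than one. Analogous results hold for vector fields.
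\end{abstract}

\section{Introduction}

The analytic classification of germs of diffeomorphisms, and of the groups they generate, begins with the linearization problem (see \cite{BM}). A germ with non resonant eigenvalues $\lambda=(\lambda_1,\dots,\lambda_n)$ is formally linearizable. The convergence of the linearization depends on the divisors $\lambda^Q-\lambda_j$, which are usually measured by
$$\omega(m)=\min\{|\lambda^Q-\lambda_j| : Q\in\N^n,\ 2\le|Q|\le m,\ 1\le j\le n\}.$$

After the work of Siegel \cite{Si}, Brjuno \cite{Br} proved convergence when the linear part is diagonalizable and
\begin{equation}\label{brjuno}
\sum_{\nu\ge0}2^{-\nu}\log\frac1{\omega(2^{\nu+1})}<\infty
\end{equation}
(see also \cite{Po,Ru}). In dimension one Yoccoz \cite{Yo} proved the converse: every multiplier that violates (\ref{brjuno}) is the multiplier of a non linearizable germ. In several variables, Cremer's argument gives non linearizable germs when $\frac1m\log\frac1{\omega(m)}$ is unbounded. Whether (\ref{brjuno}) is necessary, and what should replace it if it is not, are classical questions (see \cite{Ab}).

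The closest earlier work that we know in this direction is that of Argentieri and Corsi \cite{AC}. For analytic diffeomorphisms of tori close to a rotation, they give a sufficient condition weaker than Brjuno's. The idea that several frequencies leave room for such an improvement should be credited to them.

In this work we obtain a condition that is both necessary and sufficient. For $|Q|\ge2$ put
$$a(Q)=\max_j\ \log^+\frac1{|\lambda^Q-\lambda_j|}.$$
We say that $\lambda$ satisfies {\bf condition (S)} if there are a function $\Phi:\N^n\setminus\{0\}\to[0,\infty)$ and a constant $C$ such that, for all $P$ and $Q$,
\begin{equation}\label{S}
\Phi(P+Q)\ge\Phi(P)+\Phi(Q)+a(P+Q),\qquad \Phi(Q)\le C|Q|.
\end{equation}

Section 2 contains the definitions and a geometric form of this condition. Section 3 deals with convergence and section 4 with divergence. Together they give our main result.

\medskip
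\noindent{\bf Theorem \ref{main}} {\it Let $\lambda\in(\C^*)^n$ be non resonant. The following are equivalent.
\begin{enumerate}
\item[a)] $\lambda$ satisfies condition (S).
\item[b)] For every $N$, every $F\in\Diff(\C^N,0)$ whose linear part is diagonalizable, with eigenvalues in $\{\lambda_1,\dots,\lambda_n\}$, is analytically linearizable.
\item[c)] For every $j$, every germ in $\Diff(\C^{n+1},0)$ of the form
$$(z,w)\mapsto(\lambda_1z_1,\dots,\lambda_nz_n,\ \lambda_jw+f(z,w)),$$
with $f$ of order at least two, is analytically linearizable.
\end{enumerate}}

Thus (S) is the optimal condition among those that, like (\ref{brjuno}), depend only on the set of eigenvalues. It is also the exact condition for each non resonant diagonalizable matrix without simple eigenvalues (Corollary \ref{matrix}). Our divergent germs use one repeated eigenvalue, and we do not prove that (S) is necessary for a fixed matrix that has a simple eigenvalue.

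The implication a) $\Rightarrow$ b) is Siegel's majorant method. The new point is the converse, which says that cancellations cannot make every linearization converge when the majorant diverges. To exclude cancellations we build germs that depend on a parameter $\tau$ in the unit circle. The wanted products of small divisors then appear as Fourier coefficients in $\tau$, at frequencies that no other term reaches.

In section 5 we show that the Brjuno condition is not necessary. No repeated eigenvalue is involved here.

\medskip
\noindent{\bf Theorem \ref{example}} {\it Let $n\ge2$. There is a dense set of multiplicatively independent $\lambda\in(S^1)^n$ such that
$$\limsup_{m\to\infty}\frac1m\log\frac1{\omega(m)}\ge1$$
and every $F\in\Diff(\C^n,0)$ with eigenvalues $\lambda$ is analytically linearizable.}
\medskip

For these multipliers the terms of the series (\ref{brjuno}) do not even tend to zero. Finally, section 6 carries both theorems over to vector fields.

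\section{Preliminaries}

We write $\N=\{0,1,2,\dots\}$, $e_1,\dots,e_n$ for the canonical basis, and $|k|=\sum|k_i|$ for $k\in\R^n$. Inequalities between vectors are coordinatewise. The norm $\|f\|$ of a holomorphic function is its supremum on the unit polydisc. The norm of a vector of $\C^N$ is the maximum norm, unless we say otherwise.

Throughout, $\lambda\in(\C^*)^n$ is {\bf non resonant}, i.e. $\lambda^Q\ne\lambda_j$ for all $j$ and all $Q\in\N^n$ with $|Q|\ge2$. We put $\Lambda=\mathrm{diag}(\lambda_1,\dots,\lambda_n)$.

\begin{defi}
A {\bf tree} is a finite rooted tree in which each internal vertex has two children and each leaf has a label in $\{e_1,\dots,e_n\}$. If $B$ is a set of leaves, $[B]$ is the sum of their labels. For a vertex $v$, let $B_v$ be the set of leaves equal to or below $v$, and $Q_v=[B_v]$. The {\bf weight} of the tree is the sum of $a(Q_v)$ over the internal vertices.
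\end{defi}

The maximal weight of a tree whose labels add up to $Q$ is the least nonnegative solution of the first inequality in (\ref{S}). So (S) means that the weight of a tree is at most a constant times its number of leaves.

Only very small divisors matter. Put $X_l=2^{2^l}$, so that $X_{l+1}=X_l^2$, and
$$\cS_l=\{Q\in\N^n : 2\le|Q|\le a(Q)^3,\quad X_l\le a(Q)<X_{l+1}\}.$$
These sets are disjoint, and $|Q|\le X_l^6$ on $\cS_l$.

\begin{defi}
A {\bf gauge} is a function $\varphi:[0,\infty)^n\to[0,\infty)$ with $\varphi(tx)=t\varphi(x)$ for $t\ge0$ and $\varphi(x+y)\ge\varphi(x)+\varphi(y)$. We say that $\lambda$ satisfies {\bf condition (G)} if there are $l_0$, $C$ and gauges $\varphi_{l_0}\le\varphi_{l_0+1}\le\cdots$ such that $\varphi_l(x)\le C|x|$ and
$$\varphi_l(Q)\ge\varphi_{l-1}(Q)+a(Q)\qquad\hbox{for all } l>l_0,\ Q\in\cS_l.$$
\end{defi}

Gauges are monotone, and sums of gauges are gauges. We will see that (G) is equivalent to (S).

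A gauge describes the Reinhardt set $\{z: |z^Q|\le e^{-\varphi(Q)}\hbox{ for all }Q\}$. Each small divisor cuts a cap off this set in the direction $Q$, and (G) says that a neighborhood of $0$ survives all the cuts. The Brjuno condition gives (G) with gauges proportional to $|x|$, that is, with polydiscs. Indeed, for each nonempty $\cS_l$ let $Q_l\in\cS_l$ maximize $a(Q)/|Q|$. Those $Q_l$ with $2^\nu<|Q_l|\le2^{\nu+1}$ satisfy $\sum a(Q_l)\le3\log^+(1/\omega(2^{\nu+1}))$, so (\ref{brjuno}) implies $\sum_l a(Q_l)/|Q_l|<\infty$.

\begin{lem}\label{bands}
For $l$ large there are $b_{l,1},\dots,b_{l,n}\in[X_l,X_l^2]$ such that $a(\cS_l)$ is contained in the union of the intervals $[b_{l,\iota},2b_{l,\iota}]$.
\end{lem}

\proof Otherwise there are $Q_0,\dots,Q_n\in\cS_l$ with $a(Q_{i+1})>2a(Q_i)\ge a(Q_i)+X_l$. Put $k_i=Q_i-e_{j}$, where $j$ realizes the maximum in $a(Q_i)$. Then $\lambda^{k_i}=e^{\eta_i}$, where $|\eta_i|e^{a(Q_i)}$ lies between two positive constants depending only on $\lambda$.

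By Cramer's rule there is a nontrivial relation $\sum m_ik_i=0$ with integers $|m_i|\le n!X_l^{6n}$. The number $\sum m_i\eta_i$ belongs to $2\pi i\Z$ and is small, so it is zero. If $i$ is the first index with $m_i\neq0$, we get
$$0<|\eta_i|\le\sum_{i'>i}|m_{i'}\eta_{i'}|\le O\bigl(X_l^{6n}e^{-X_l}\bigr)\,|\eta_i|,$$
which is impossible for $l$ large.\fin

\section{Convergent linearizations}

The first proposition is the classical majorant argument \cite{Si,Br,Po}.

\begin{prop}\label{suff}
Suppose that $\lambda$ satisfies (S). Let $F\in\Diff(\C^N,0)$ have diagonalizable linear part with eigenvalues in $\{\lambda_1,\dots,\lambda_n\}$. Then $F$ is analytically linearizable.
\end{prop}

\proof After a linear change of coordinates, $F(x)=Ax+f(x)$, where $A=\mathrm{diag}(\lambda_{\pi(1)},\dots,\lambda_{\pi(N)})$ and the Taylor coefficients of $f$ have norm at most $1$. For $R\in\N^N$ put $\bar R=\sum R_ie_{\pi(i)}\in\N^n$. The formal solution $H=\sum H_Rx^R$ of $H\circ A=F\circ H$ tangent to the identity satisfies $(\lambda^{\bar R}-A)H_R=(f\circ H)_R$ for $|R|\ge2$. Hence
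$$\|H_R\|\le e^{a(\bar R)}\sum_{k\ge2}N^k\sum_{R_1+\dots+R_k=R}\|H_{R_1}\|\cdots\|H_{R_k}\|,$$
where the $R_i$ are nonzero. Let $\sigma=\sum\sigma_Rx^R$ be the solution of
$$\sigma=x_1+\dots+x_N+\sum_{k\ge2}(N\sigma)^k,\qquad\sigma(0)=0.$$
It converges by the implicit function theorem. From (\ref{S}) we have $\Phi(\bar R)\ge a(\bar R)+\sum\Phi(\bar R_i)$. By induction, $\|H_R\|\le\sigma_Re^{\Phi(\bar R)}\le\sigma_Re^{C|R|}$.\fin

The next proof refines the Siegel--Brjuno counting of small divisors, keeping track of their directions.

\begin{prop}\label{GS}
Condition (G) implies condition (S).
\end{prop}

\proof We may take $l_0$ as large as we wish. Fix a large $s_0\ge2X_{l_0+1}$, and then a tree with $N$ leaves.

\medskip
{\it Blocks.} Given $j$ and $s\ge s_0$, mark the internal vertices $v$ with $|\lambda^{Q_v}-\lambda_j|<e^{-s}$. They form a forest under the ancestor relation. To each vertex $v$ with at most one child in this forest we attach a nonempty set of leaves $B$, called its block, and an index $Q(B)$.
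\begin{itemize}
\item If $v$ has no child, then $B=B_v$ and $Q(B)=[B]$.
\item If $v$ has one child $v'$, then $B=B_v\setminus B_{v'}$ and $Q(B)=[B]+e_i$, where the $i$-th coordinate of $[B]$ is a largest one.
\end{itemize}
In the second case $\lambda^{[B]}=\lambda^{Q_v}/\lambda^{Q_{v'}}=1+O(e^{-s})$. So in both cases
\begin{equation}\label{block}
a(B):=a(Q(B))\ge s/2,\qquad [B]\le Q(B)\le\Bigl(1+\frac n{\#B}\Bigr)[B].
\end{equation}

Let $\cB(j,s)$ be the family of these blocks. They are pairwise disjoint. In a forest, the vertices with two or more children are no more numerous than those with none. Hence there are at most $2\,\#\cB(j,s)$ marked vertices.

We say that a set {\it splits} $B$ if it meets $B$ without containing it. If $B_u$ splits the block of $v$, then $u$ is strictly below $v$, and is neither $v'$ nor below $v'$. So $v$ is the lowest marked ancestor of $u$. Therefore each set $B_u$ splits at most one block of $\cB(j,s)$.

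\medskip
{\it One family for each $l$.} The weight of the tree is
$$W=\int_0^\infty\#\{v: a(Q_v)>s\}\,ds\le s_0N+2\sum_j\int_{s_0}^\infty\#\cB(j,s)\,ds.$$
At most $N/s^2$ blocks of $\cB(j,s)$ have more than $s^2$ leaves. The others satisfy $|Q(B)|\le s^2+1\le a(B)^3$, so $Q(B)\in\cS_l$ for some $l>l_0$.

Let $\cB_l(j,s)$ consist of the blocks with $Q(B)\in\cS_l$. Among these families, as $j$ and $s$ vary, choose one, $\cB_l$, for which $W_l=\sum_{B\in\cB_l}a(B)$ is maximal. Let $[b,2b]$ be one of the intervals of Lemma \ref{bands}. The number of $B\in\cB_l(j,s)$ with $a(B)\in[b,2b]$ is at most $W_l/b$, and by (\ref{block}) it is zero for $s>4b$. Thus $\int_{s_0}^\infty\#\cB_l(j,s)\,ds\le4nW_l$, and
\begin{equation}\label{W}
W\le(s_0+2n)N+8n^2\sum_{l>l_0}W_l.
\end{equation}

\medskip
{\it Nesting.} Keep only the families $\cB_l$ with $l$ of one given parity, and call $l$ the level of their blocks. Delete each block that is split by a block of higher level.

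If $B'=B_v\setminus B_{v'}$ splits $B$, then $B_v$ or $B_{v'}$ splits $B$. So a block $B'$ of level $l'$ splits at most two blocks of each lower level. The sum of $a$ over those blocks is at most
$$2\sum_{l\le l'-2}X_{l+1}\le4X_{l'-1}\le a(B')/2.$$
Hence the remaining blocks carry at least half of the sum of the $W_l$ of this parity. Two remaining blocks are disjoint, or else the one of lower level is contained in the other.

For a block $B$ of level $l$, (\ref{block}) gives $\varphi_l(Q(B))\le\varphi_l([B])+nC$. Since $l_0$ is large, (G) yields
\begin{equation}\label{incr}
\varphi_l([B])\ge\varphi_{l-1}([B])+a(B)/2.
\end{equation}

We claim that, for any set $E$ of leaves, the sum of $a(B)/2$ over the remaining blocks $B\subset E$ of level at most $l$ does not exceed $\varphi_l([E])$. This is trivial for $l=l_0$. For $l>l_0$, divide $E$ into the remaining blocks of level $l$ contained in it and a rest $E'$. Each remaining block of lower level contained in $E$ lies in one of these parts. Apply the claim for $l-1$ to each part, then (\ref{incr}), and finally the superadditivity of $\varphi_l$. This proves the claim.

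Taking for $E$ all the leaves and adding the two parities, we get $\sum W_l\le8CN$. By (\ref{W}), $W$ is at most a constant times $N$.\fin

\section{Divergent linearizations}

Fix $j$. The operator
$$\cL h(z)=h(\Lambda z)-\lambda_jh(z)$$
multiplies $z^Q$ by $\lambda^Q-\lambda_j$, so it is invertible on formal series of order at least two. If $f(z,w)$ has order at least two, the equation
\begin{equation}\label{E}
\cL h=f(z,h)
\end{equation}
has a unique formal solution $h=\sum_{|Q|\ge2}h_Q(f)z^Q$. It is the $z$-adic limit of the iterates of $h\mapsto\cL^{-1}f(z,h)$, starting from any series of order at least two. By induction, $h_Q(f)$ is a polynomial of degree at most $|Q|-1$ in finitely many coefficients of $f$.

Let $H$ be the formal linearization, tangent to the identity, of the germ $(\Lambda z,\lambda_jw+f)$. By non resonance $H$ is unique and $H(z,0)=(z,h(z))$. So $h$ converges if the germ is analytically linearizable.

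The following lemma uses an idea of Il'yashenko \cite{Il} and P\'erez-Marco \cite{PM}.

\begin{lem}\label{uniform}
Suppose that the solution of (\ref{E}) converges for every convergent $f$. Then there is $C_0$ such that $|h_Q(f)|\le e^{C_0|Q|}$ for all $Q$ and all $f$ with $\|f\|\le1$.
\end{lem}

\proof Consider the Banach space of bounded holomorphic functions of order at least two on the unit polydisc. It is the union of the closed sets $\{f:|h_Q(f)|\le M^{|Q|}\hbox{ for all }Q\}$, $M\in\N$. By Baire's theorem one of them contains a closed ball, with center $f_0$ and radius $\delta\le1$.

Let $\|f\|\le1$ and $r=\delta/(1+\|f_0\|)$. The polynomial $t\mapsto h_Q(f_0+t(f-f_0))$ has degree at most $|Q|$ and is bounded by $M^{|Q|}$ on $|t|\le r$. So its value at $t=1$ has modulus at most $(M/r)^{|Q|}$.\fin

There may be many small divisors at the same scale. The next lemma, a quantitative Noether normalization, encodes the corresponding monomials in $n+1$ polynomials. From now on, $c$ denotes constants that depend only on $n$.

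\begin{lem}\label{noether}
Let $q\ge2$ and $V\ge0$. Let $\cR\subset\{Q\in\N^n:|Q|\le q\}$, and for $Q\in\cR$ let $s_Q=\gamma_Qz^Q$ with $0<\gamma_Q\le e^V$. There are linear combinations $U_0,\dots,U_n$ of the $s_Q$, with coefficients of modulus at most $q^c$, such that:
\begin{enumerate}
\item $|s_Q(z)|\le\max_i|U_i(z)|$ for all $z\in\C^n$ and $Q\in\cR$.
\item For every $(\nu_Q)\in\N^{\cR}$ there is a polynomial $P(z,y_0,\dots,y_n)$ with
$$P(z,U_0,\dots,U_n)=\prod_Qs_Q^{\nu_Q},\qquad\|P\|\le\exp\bigl(q^c(1+V)\bigr).$$
\end{enumerate}
\end{lem}

The bound on $\|P\|$ does not depend on the exponents $\nu_Q$.

\medskip
\proof If $\cR$ is empty, take $U_i=0$ and $P=1$. Otherwise let $N=\#\cR\le(q+1)^n$ and $s=(s_Q):\C^n\to\C^N$. Let $\cX$ be the Zariski closure of $\{u\,s(z):u\in\C,\ z\in\C^n\}$. It is an irreducible cone of dimension $k\le n+1$. By B\'ezout's theorem its degree $D$ is at most $q^n$.

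We first find a linear map $G:\C^N\to\C^k$, with entries of modulus at most $q^c$, such that
\begin{equation}\label{proj}
\|Gx\|\ge2\|x\|\qquad\hbox{for all }x\in\cX.
\end{equation}
Let $Z$ be the intersection of $\cX$ with the Euclidean unit sphere. For $0<\delta<1$, let $Z_\delta$ be a maximal $\delta$-separated subset of $Z$ for the Euclidean distance. The volume of $\cX$ in a Euclidean ball of radius $r$ centered on $\cX$ is at least $\pi^kr^{2k}/k!$, by Lelong's inequality. If the center is $0$, it equals $D\pi^kr^{2k}/k!$ (see \cite{Ch}). The balls of radius $\delta/2$ centered on $Z_\delta$ are disjoint and lie between the spheres of radii $1\pm\delta/2$. Hence $\#Z_\delta\le cD\delta^{1-2k}$.

Let $G_0$ be a $k\times N$ matrix of independent standard complex Gaussian variables, and put $T=\sqrt{2kN}$. With probability at least $1/2$, its Hilbert--Schmidt norm is at most $T$. For $x\in Z$, the probability that $\|G_0x\|\le2T\delta$ is at most $(2T\delta)^{2k}$. Choose $\delta=q^{-c}$ so small that $\#Z_\delta\,(2T\delta)^{2k}<1/2$. Then some $G_0$ has Hilbert--Schmidt norm at most $T$ and satisfies $\|G_0x\|>2T\delta$ on $Z_\delta$. It follows that $\|G_0x\|\ge T\delta$ on $Z$, and $G=2G_0/(T\delta)$ satisfies (\ref{proj}).

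Let the $U_i$ be the components of $G\circ s$, completed by zeros if $k<n+1$. Item 1 follows from (\ref{proj}).

By (\ref{proj}), $G:\cX\to\C^k$ is a finite map of degree $D$. For each coordinate $x_Q$, the product
$$\chi_Q(y,\xi)=\prod_{x\in\cX,\ Gx=y}(\xi-x_Q),$$
taken with multiplicities, is therefore a polynomial in $(y,\xi)$, monic of degree $D$ in $\xi$. For $\|y\|\le1$ its roots have modulus at most $1/2$. The remainder of the division of $\xi^\nu$ by $\chi_Q$ is a polynomial $R_{Q,\nu}(y,\xi)$. For $\|y\|\le1$ it is given by
$$R_{Q,\nu}(y,\xi)=\frac1{2\pi i}\int_{|\eta|=1}\frac{\eta^\nu}{\chi_Q(y,\eta)}\cdot\frac{\chi_Q(y,\eta)-\chi_Q(y,\xi)}{\eta-\xi}\,d\eta.$$
For $|\xi|\le e^V$ the two factors are bounded by $2^D$ and $D(2e^V)^D$.

Since $\chi_Q(Gs(z),s_Q(z))=0$, the polynomial $P=\prod_QR_{Q,\nu_Q}(y,s_Q(z))$ satisfies the identity in item 2. Its norm is at most $(D(4e^V)^D)^N$, which gives the bound.\fin

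We now choose a sparse sequence of scales. Let $M$ and $l_1$ be large integers, and put $Y_k=X_{l_1+Mk}$ for $k\ge0$. For $k\ge1$ choose any $b_k\in[Y_k,Y_k^2]$, and let
$$\cR_k=\{Q\in\cS_{l_1+Mk}:|\lambda^Q-\lambda_j|\le e^{-b_k}\}.$$
Put $\kappa=1/(4n+8)$ and $\psi_0=0$. Define recursively
$$v(Q)=\psi_{k-1}(Q)+\kappa b_k\qquad(Q\in\cR_k),$$
$$\psi_k(x)=\max\Bigl\{\sum_R\theta_R\,v(R):\ \theta_R\ge0,\ \sum_R\theta_RR\le x\Bigr\},$$
where $R$ runs over $\cR_1\cup\dots\cup\cR_k$. The $\psi_k$ form a nondecreasing sequence of gauges, and
\begin{equation}\label{psi}
\psi_k(Q)\ge\psi_{k-1}(Q)+\kappa b_k\qquad(Q\in\cR_k).
\end{equation}

\begin{prop}\label{key}
Suppose that the solution of (\ref{E}) converges for every convergent $f$. If $M$ and $l_1$ exceed constants that depend only on $n$, there is $C_1$ such that $\psi_k(x)\le C_1|x|$ for all $k$ and $x$.
\end{prop}

\proof By induction $\psi_k(x)\le(b_1+\dots+b_k)|x|$, so $v(Q)\le Y_k^9$ on $\cR_k$. Apply Lemma \ref{noether} to the monomials
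$$s_Q=e^{v(Q)}z^Q,\qquad Q\in\cR_k,$$
with $q=Y_k^6$ and $V=Y_k^9$. We obtain polynomials $U_{k,0},\dots,U_{k,n}$, which we say have level $k$. To each $U_{k,i}$ we associate a variable $y_{k,i}$. We write $P(z,U)$ for the result of substituting $U_{k,i}$ for each $y_{k,i}$ in $P(z,y)$.

\medskip
{\it Step 1: each level is expressed through the lower ones.} Let $Q\in\cR_k$, and let $(\theta_R)$ realize the maximum that defines $\psi_{k-1}(Q)$. Put
$$\nu_R=\max(\lceil\theta_R\rceil-2,0),\qquad\Delta=Q-\sum\nu_RR\in\N^n.$$
Then $0\le\theta_R-\nu_R\le2$. Also $|\Delta|\ge2$, because either $\Delta=Q$ or $\Delta\ge R$ for some $R$. We have
$$s_Q=\exp\Bigl(\kappa b_k+\sum_R(\theta_R-\nu_R)v(R)\Bigr)\,z^\Delta\prod_Rs_R^{\nu_R}.$$
Apply item 2 of Lemma \ref{noether} to each level less than $k$. We get a polynomial $P_Q(z,y)$, divisible by $z^\Delta$ and involving only the $y$ of levels less than $k$, with
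$$P_Q(z,U)=s_Q,\qquad\|P_Q\|\le\exp(\kappa b_k+Y_{k-1}^c).$$

Write $U_{k,i}=\sum g_Qs_Q$ with $|g_Q|\le Y_k^c$, and define
$$\hat U_{k,i}=\sum_{Q\in\cR_k}g_QP_Q,\qquad\Pi_{k,i}=\sum_{Q\in\cR_k}(\lambda^Q-\lambda_j)g_QP_Q.$$
Then
\begin{equation}\label{subst}
\hat U_{k,i}(z,U)=U_{k,i},\qquad\Pi_{k,i}(z,U)=\cL U_{k,i}.
\end{equation}

Put $E_k=e^{2\kappa b_k}$ and $\beta_{k,i}=E_k^{\,i+1}$. The sum of $\beta_{k',i}\|U_{k',i}\|$ over the levels $k'<k$ is at most $\exp(Y_{k-1}^c)$. None of the constants $c$ so far depends on $M$. Since $Y_k=Y_{k-1}^{2^M}$, we can choose $M$ so that $Y_{k-1}^c\le\sqrt{Y_k}$ for all of them. As $b_k\ge Y_k$ and $l_1$ is large, we obtain
\begin{equation}\label{norms}
\begin{gathered}
\|\hat U_{k,i}\|\le\frac{E_k}{n+1},\qquad\|\Pi_{k,i}\|\le E_ke^{-b_k},\\
1+\sum_{k'<k}\sum_i\beta_{k',i}\|U_{k',i}\|\le\frac{E_k}{n+1}.
\end{gathered}
\end{equation}

\medskip
{\it Step 2: a circle of germs.} Fix $K$. Number the pairs $(k,i)$ with $k\le K$ lexicographically by $m=1,\dots,L$, and write $U_m$, $\hat U_m$, $\Pi_m$, $\beta_m$, $y_m$ accordingly. Let $k(m)$ be the level of $m$. Put
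$$d=2^{L+1},\qquad d_m=d-d/2^m\quad(1\le m\le L+1).$$
Define $t_m\in\C[z,w,\tau,\tau^{-1}]$ recursively by
\begin{equation}\label{t}
\beta_m\tau^{d_m}t_m=w-\sum_{k(r)<k(m)}\beta_r\tau^{d_r}U_r(z)-\sum_{\substack{r<m\\ k(r)=k(m)}}\beta_r\tau^{d_r}\hat U_r(z,t).
\end{equation}
This makes sense because $\hat U_r$ involves only variables of level less than $k(r)$. Let
$$f_\tau(z,w)=\sum_{m=1}^L\beta_m\tau^{d_m}\Pi_m(z,t).$$
It has order at least two, since every $P_Q$ is divisible by a monomial in $z$ of degree at least two.

Let $|\tau|=1$. We check by induction that $\|t_m\|\le1$. By (\ref{norms}), the term $w$ and the first sum in (\ref{t}) together have norm at most $\beta_m/(n+1)$. The second sum has at most $n$ terms, and each has norm at most $\beta_rE_{k(m)}/(n+1)\le\beta_m/(n+1)$. This gives $\|t_m\|\le1$. Consequently
\begin{equation}\label{small}
\|f_\tau\|\le(n+1)\sum_kE_k^{n+2}e^{-b_k}=(n+1)\sum_ke^{-b_k/2}\le1.
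\end{equation}

\medskip
{\it Step 3: the solution modulo $\tau^d$.} Put
$$h^*=\sum_{m=1}^L\beta_m\tau^{d_m}U_m(z).$$
Let $\mathcal H$ be the set of $h\in\C[\tau][[z]]$, of order at least two in $z$, with $h\equiv h^*\pmod{\tau^d}$. We claim that for $h\in\mathcal H$ the series $\tilde t_m=t_m(z,h,\tau)$ belongs to $\C[\tau][[z]]$, and
\begin{equation}\label{digit}
\tilde t_m\equiv U_m\pmod{\tau^{d/2^{m+1}}}.
\end{equation}

Suppose this is known for the indices less than $m$, and let $r\le m$. The polynomials $\hat U_r$ and $\Pi_r$ involve only variables of index less than $r$. For these, the congruence (\ref{digit}) holds at least modulo $\tau^{d/2^r}$. Since $d_r+d/2^r=d$, (\ref{subst}) gives
\begin{equation}\label{cong}
\tau^{d_r}\hat U_r(z,\tilde t)\equiv\tau^{d_r}U_r,\qquad\tau^{d_r}\Pi_r(z,\tilde t)\equiv\tau^{d_r}\cL U_r\pmod{\tau^d}.
\end{equation}
Substituting in (\ref{t}) we get
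$$\beta_m\tau^{d_m}\tilde t_m\equiv\sum_{r\ge m}\beta_r\tau^{d_r}U_r\pmod{\tau^d}.$$
As $d_{m+1}-d_m=d/2^{m+1}$ and $d_{m+1}<d$, the claim follows.

By (\ref{cong}), $f_\tau(z,h)\equiv\cL h^*\pmod{\tau^d}$. So the map $h\mapsto\cL^{-1}f_\tau(z,h)$ preserves $\mathcal H$. Its iterates converge $z$-adically, and hence the solution of (\ref{E}) for $f_\tau$ belongs to $\mathcal H$.

\medskip
{\it Step 4: conclusion.} Step 3 shows that $h_Q(f_\tau)$ is a polynomial in $\tau$, and that its coefficient of $\tau^{d_m}$ is the coefficient of $z^Q$ in $\beta_mU_m$. By (\ref{small}) and Lemma \ref{uniform}, $|h_Q(f_\tau)|\le e^{C_0|Q|}$ on the unit circle. By Cauchy's inequality, the coefficient of $z^Q$ in $U_m$ has modulus at most $e^{C_0|Q|}$.

Let $\rho=e^{-C_0}/2$. Then $|U_m(\rho,\dots,\rho)|\le2^n$ for every $m$. Item 1 of Lemma \ref{noether} gives
$$e^{v(Q)}\rho^{|Q|}\le2^n\qquad(Q\in\cR_1\cup\dots\cup\cR_K).$$
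Thus $v(Q)\le C_1|Q|$ with $C_1=C_0+(n+1)\log2$, and so $\psi_K(x)\le C_1|x|$. The constant does not depend on $K$.\fin

\begin{teo}\label{main}
Let $\lambda\in(\C^*)^n$ be non resonant. The following are equivalent.
\begin{enumerate}
\item[a)] $\lambda$ satisfies condition (S).
\item[b)] For every $N$, every $F\in\Diff(\C^N,0)$ whose linear part is diagonalizable, with eigenvalues in $\{\lambda_1,\dots,\lambda_n\}$, is analytically linearizable.
\item[c)] For every $j$, every germ $(\Lambda z,\lambda_jw+f(z,w))$ in $\Diff(\C^{n+1},0)$, with $f$ of order at least two, is analytically linearizable.
\item[d)] $\lambda$ satisfies condition (G).
\end{enumerate}
\end{teo}

\proof Propositions \ref{GS} and \ref{suff} give d) $\Rightarrow$ a) $\Rightarrow$ b), and b) $\Rightarrow$ c) is immediate.

Assume c). Take $M$ and $l_*$ large enough for Proposition \ref{key} and Lemma \ref{bands}. For $j,\iota\in\{1,\dots,n\}$ and $l_*\le l_1<l_*+M$, let $\psi_k^{j,\iota,l_1}$ be the gauges constructed above with $b_k=b_{l_1+Mk,\iota}$. For $l\ge l_0:=l_*+M$ define
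$$\varphi_l=\frac2\kappa\sum_{j,\iota,l_1}\psi^{j,\iota,l_1}_{\lfloor(l-l_1)/M\rfloor}.$$
This is a nondecreasing sequence of gauges. By Proposition \ref{key} it is bounded by a multiple of $|x|$.

Let $l>l_0$ and $Q\in\cS_l$. Write $l=l_1+Mk$. Choose $j$ with $|\lambda^Q-\lambda_j|=e^{-a(Q)}$, and $\iota$ with $b_{l,\iota}\le a(Q)\le2b_{l,\iota}$. Then $Q$ lies in the corresponding set $\cR_k$, and (\ref{psi}) gives
$$\varphi_l(Q)-\varphi_{l-1}(Q)\ge2b_{l,\iota}\ge a(Q).$$
This is (G).\fin

\begin{coro}\label{matrix}
Let $A\in Gl(N,\C)$ be diagonalizable and non resonant, with no simple eigenvalue. All germs with linear part $A$ are analytically linearizable if and only if the spectrum of $A$ satisfies (S).
\end{coro}

\proof Let $\lambda$ list the distinct eigenvalues. If (S) holds, use b). If it fails, some germ as in c) is not analytically linearizable. Its product with a suitable linear map has linear part conjugate to $A$. The formal linearization tangent to the identity is unique, so that of the product diverges too.\fin

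When all the eigenvalues have modulus one, analytic and topological linearizability are equivalent for these germs \cite[section 3]{BM}. So in that case (S) also answers the topological problem.

\section{Multipliers that do not satisfy the Brjuno condition}

For $n=1$, conditions (S) and (\ref{brjuno}) are equivalent, by section 2, Theorem \ref{main} and Yoccoz's theorem. For $n\ge2$, caps cut in different directions need not add up.

\begin{teo}\label{example}
Let $n\ge2$. There is a dense set of multiplicatively independent $\lambda\in(S^1)^n$ that satisfy (S) and
$$\limsup_{m\to\infty}\frac1m\log\frac1{\omega(m)}\ge1.$$
Every $F\in\Diff(\C^n,0)$ with such eigenvalues is analytically linearizable.
\end{teo}

\proof Write $\|x\|_\Z$ for the distance from $x$ to $\Z$. Choose a Diophantine vector $\alpha'=(\alpha_1,\dots,\alpha_{n-1})$, so that for some $\gamma>0$ and $\sigma\ge1$
$$\|\langle k,\alpha'\rangle\|_\Z\ge\gamma|k|^{-\sigma}\qquad(0\ne k\in\Z^{n-1}).$$
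Let $p_1$ be a large integer. Given $p_i$, Dirichlet's theorem provides an integer $1\le u_i\le e^{p_i}$ with $\|u_i\alpha_1\|_\Z\le e^{-p_i}$. Put $p_{i+1}=p_i+u_i$. Then
$$(\gamma e^{p_i})^{1/\sigma}\le p_{i+1}\le2e^{p_i},\qquad\|u_i\alpha_1\|_\Z\ge\gamma e^{-\sigma p_i}.$$
Let $\alpha_n$ represent the limit of $-p_i\alpha_1$ in $\R/\Z$. Put $\alpha=(\alpha',\alpha_n)$, $\lambda_j=\exp(2\pi\sqrt{-1}\,\alpha_j)$ and $r_i=p_ie_1+e_n$. We have
\begin{equation}\label{theta}
\tfrac12\gamma e^{-\sigma p_i}\le\|\langle r_i,\alpha\rangle\|_\Z\le2e^{-p_i}.
\end{equation}
Hence $\omega(p_i+2)\le4\pi e^{-p_i}$, which gives the inequality in the statement. These $\lambda$ are dense, because Diophantine vectors are dense and the numbers $-p_1\alpha_1$, for $p_1$ large, are dense modulo $1$.

We next locate all the very small divisors. Given $0\ne k\in\Z^n$, let $i$ be the least index with $|k|\le e^{p_i/(4\sigma)}$. Then $p_i\le\max(p_1,2|k|^{4\sigma})$. The vector $k-k_nr_i$ lies in $\Z^{n-1}\times\{0\}$ and has length at most $2|k|p_i$. If it is nonzero, then
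$$\|\langle k,\alpha\rangle\|_\Z\ge\gamma(2|k|p_i)^{-\sigma}-2|k|e^{-p_i}\ge\tfrac12\gamma(2|k|p_i)^{-\sigma}.$$
This is at least a constant times a fixed negative power of $|k|$. If it is zero, then $\|\langle k,\alpha\rangle\|_\Z=|k_n|\,\|\langle r_i,\alpha\rangle\|_\Z\neq0$. In particular the $\lambda_j$ are multiplicatively independent.

Apply this to $k=Q-e_j$, where $Q\in\cS_l$ and $j$ realizes $a(Q)$. In the first case $a(Q)=O(\log|Q|)$. Since $|Q|\le a(Q)^3$, that case does not occur for $l$ large. So $Q=mr_i+e_j$, and $m\ge1$ because $Q\in\N^n$. By (\ref{theta}) and the choice of $i$,
\begin{equation}\label{ap}
p_i/2\le a(Q)\le(\sigma+1)p_i.
\end{equation}

Consider the gauges $\chi_0=0$ and $\chi_i(x)=\min(x_1,p_ix_n)$. They are nondecreasing in $i$ and bounded by $|x|$. For $Q$ as above, with $p_0=0$,
$$\chi_i(Q)-\chi_{i-1}(Q)\ge mp_i-(m+1)p_{i-1}\ge p_i/2.$$
Let $i(l)$ be the number of indices $i\geq1$ with $p_i<2X_{l+1}$, and put
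$$\varphi_l=2(\sigma+1)\bigl(\chi_{i(l)}+\chi_{i(l-1)}\bigr).$$
For $l$ large and $Q\in\cS_l$, (\ref{ap}) gives $2X_{l-1}\le p_i<2X_{l+1}$, that is, $i(l-2)<i\le i(l)$. Therefore
$$\varphi_l(Q)-\varphi_{l-1}(Q)=2(\sigma+1)\bigl(\chi_{i(l)}-\chi_{i(l-2)}\bigr)(Q)\ge(\sigma+1)p_i\ge a(Q).$$
So (G) holds, and Propositions \ref{GS} and \ref{suff} finish the proof.\fin

\section{Vector fields}

Let $\alpha\in\C^n$ be non resonant in the additive sense, i.e. $\langle Q,\alpha\rangle\ne\alpha_j$ for $|Q|\ge2$. Define $a(Q)$, $\omega(m)$ and conditions (S) and (G) with the divisors $\langle Q,\alpha\rangle-\alpha_j$. In dimension two the Brjuno condition is necessary for the linearization of all vector fields with eigenvalues $\alpha$, by P\'erez-Marco and Yoccoz \cite{PY}.

\begin{teo}
The following are equivalent.
\begin{enumerate}
\item[a)] $\alpha$ satisfies (S).
\item[b)] Every germ of analytic vector field vanishing at $0$, in any dimension, whose linear part is diagonalizable with eigenvalues in $\{\alpha_1,\dots,\alpha_n\}$, is analytically linearizable.
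\item[c)] The same holds in dimension $n+1$.
\end{enumerate}
Moreover, for every $n\ge3$ there is an $\alpha\in\R^n$ with rationally independent coordinates that satisfies (S) and violates the Brjuno condition.
\end{teo}

\proof Replace the conjugacy equation of Proposition \ref{suff} by $DH(x)Ax=AH+f\circ H$, and the operator of section 4 by
$$\cL h=\sum_i\alpha_iz_i\frac{\partial h}{\partial z_i}-\alpha_jh.$$
The recursions for the coefficients are the same, with the new divisors. The form of the divisors was used in only two other places. In Lemma \ref{bands}, take $\eta_i=\langle k_i,\alpha\rangle$; then $\sum m_i\eta_i=0$ directly. For (\ref{block}), use $\langle[B],\alpha\rangle=\langle Q_v-Q_{v'},\alpha\rangle=O(e^{-s})$. This proves the equivalence.

For the last assertion, take the vector $\alpha^0\in(0,1)^{n-1}$ built in the proof of Theorem \ref{example} for the dimension $n-1$, and put $\alpha=(\alpha^0,-1)$. Let $0\ne k=(k^0,k_n)\in\Z^n$. If $|\langle k,\alpha\rangle|<1/2$, then $k^0\ne0$ and $|\langle k,\alpha\rangle|=\|\langle k^0,\alpha^0\rangle\|_\Z$. So the analysis of the divisors in that proof applies to $k^0$, and the gauges $\min(x_1,p_ix_{n-1})$ give (G) in the same way. On the other hand, (\ref{theta}) gives $\omega(2p_i+3)\le2e^{-p_i}$, so the series (\ref{brjuno}) diverges.\fin

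\end{document}
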